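# Local limit law for wave packets in the Anderson model on the random regular graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time shape of an initially localized wave packet in the Anderson model on a large random regular graph (RRG), throughout the delocalized phase. We prove that the probability $\Pi(x,t)$ of finding the particle at distance $x$ at time $t$ is an energy mixture of Gaussians, with a positive velocity $v(E)$ and a positive diffusion constant $D(E)$. On the limiting tree this law holds at every $x$ and $t$, for almost every sample, with an explicit error and without time averaging. It fixes the shape of the front and of the tails ahead of and behind it. For a smooth energy window, the mean displacement is a linear function of time up to corrections smaller than any power of $1/t$. On a graph with $L$ sites, the law describes the averaged packet up to times of order $\ln L$.

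---

*Introduction*— Strong disorder can keep an isolated interacting system from thermalizing [1]. Relaxation near this many-body localized (MBL) phase is slow, and at accessible sizes it is hard to tell whether the observed anomalous transport is asymptotic. Because Fock space is hierarchical [2], the Anderson model on the RRG has become a standard testing ground for this question.

De Tomasi, Bera, Scardicchio and Khaymovich [3] computed the radial distribution $\Pi(x,t)$ of a wave packet on the RRG. At intermediate disorder they found a front $X_{\rm front}\sim t^\beta$ with $\beta<1$, a scaling collapse around it, and a space-time factorization behind it. They left open what survives at infinite size and time. A subdiffusive Thouless time was later extracted from spectral data [4]. Field theory [5,6] predicts instead that the particle behaves at large scales like a classical random walker on the tree, whose distance grows linearly.

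The rigorous results concern the Bethe lattice, which is the local limit of the RRG. Klein proved ballistic spreading at weak disorder [7]. Aizenman and Warzel [8] treated the whole absolutely continuous spectrum. They showed that the probability of remaining within distance $bt$, averaged over disorder and over times of order $t$, is at most $Cb+o(1)$. This excludes an asymptotic $\beta<1$, but it does not determine the packet. Recent progress has addressed the mobility edge [9], level statistics at weak disorder [10], new proofs of extended states [11], and dynamics on Erdős–Rényi graphs [12]. To our knowledge, the shape of the packet on the Bethe lattice has been derived rigorously only without disorder, where it has an Airy front [13].

In this work we prove a local limit theorem for $\Pi(x,t)$ at any disorder strength at which the energy window is delocalized. It replaces the numerical collapses of Ref. [3] with asymptotic formulas, and the averaged bound of Ref. [8] with a pointwise law valid sample by sample.

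*Model and methods*— On a graph of degree $K+1\ge3$ we consider

$$H=-\sum_{r\sim r'}|r\rangle\langle r'|+\sum_r V_r|r\rangle\langle r| .\tag{1}$$

The $V_r$ are independent, with a common bounded density $\varrho$ supported in $[-W/2,W/2]$. The box distribution of Ref. [3] is included. We work on the Bethe lattice and return to finite graphs in Theorem 4.

Let $I=[E_-,E_+]$. Let $f\not\equiv0$ be a real function that is smooth on $I$ and zero outside $I$. We call $f=1_I$ the *sharp window*, and any $f\in C_c^\infty(E_-,E_+)$ a *smooth window*. With $|r|$ the distance from the origin, put

$$\psi_t=e^{-iHt}f(H)|0\rangle,\qquad Z=\|\psi_0\|^2,\qquad \Pi(x,t)=\frac1Z\sum_{|r|=x}|\psi_t(r)|^2 .\tag{2}$$

For the sharp window, the disorder average $\mathbb E\,\Pi(x,t)$ is the observable of Ref. [3].

Write $G(0,r;z)=\langle0|(H-z)^{-1}|r\rangle$. Let $\Gamma(z)$ be the cavity Green function [14], that is, the root Green function of the tree in which every site has $K$ children. We define the delocalized phase as

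$$\mathcal E=\{E:\ \operatorname{Im}\Gamma(E+i\eta)\text{ does not tend to }0\text{ in probability as }\eta\downarrow0\}.\tag{3}$$

For almost every $E\notin\mathcal E$ one has $\operatorname{Im}G(0,0;E+i0)=0$ almost surely, so $\mathcal E$ carries the entire absolutely continuous spectrum. For $K=2$ and box disorder, numerics place $E=0$ in $\mathcal E$ for $W<W_{\rm AT}\approx18.1$ [3,15]. **Our only assumption is $I\subset\mathcal E$.**

Appendix C shows that $\mathcal E$ is open and that the boundary values $G(0,r;E)=G(0,r;E+i0)$ are almost surely smooth there. Set

$$\rho_{0r}(E)=\pi^{-1}\operatorname{Im}G(0,r;E),\qquad \rho=\mathbb E\rho_{00},\qquad \nu=f^2\rho_{00}/Z .$$

Thus $\nu$ is the normalized energy distribution of the packet.

Two deterministic coefficients govern the dynamics. The first is

$$v(E)=\frac1{\tau(E)}=\frac{(K+1)\,T(E)}{2\pi\rho(E)},\qquad T(E)=\mathbb E\,\frac{4\operatorname{Im}a\,\operatorname{Im}b}{|1-ab|^2},\tag{4}$$

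where $a,b$ are independent copies of $\Gamma(E)$. Here $T$ is the mean transmission through a bond, as in the Landauer approach of Ref. [16]. Equation (4) is a quantum analogue of the speed formula for random conductances on trees [17].

The second coefficient comes from the correlators

$$C_x^\pm(E_1,E_2)=\sum_{|r|=x}G(0,r;E_1)\,G^\pm(0,r;E_2),\qquad G^+=G,\quad G^-=\overline G,\tag{5}$$

and is given by

$$D=\tfrac12\sigma^2v^3,\qquad \sigma^2(E)=-\lim_{x\to\infty}\frac1x\,\partial_\omega^2\ln\mathbb E\,C_x^-\big(E+\tfrac\omega2,E-\tfrac\omega2\big)\Big|_{\omega=0}.\tag{6}$$

Physically, $\tau$ and $\sigma^2$ are the mean and the variance of the time delay per generation.

Let $v_{\min}$ and $v_{\max}$ be the extreme values of $v$ on $I$, and let $v_\pm=v(E_\pm)$. For the sharp window we find four regions in the $(x,t)$ plane.

(i) Ahead of the front, $x>v_{\max}t$, the packet has an inverse-square tail. It is unperturbed for $x\gg t$.

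(ii) At the front, $x\simeq v_{\max}t$, a nondegenerate maximum of $v$ produces a peak of width $t^{1/2}$ and height $t^{-3/4}$, with a universal profile.

(iii) Inside the cone $v_{\min}t<x<v_{\max}t$, the product $t\,\Pi(x,t)$ converges to a function of $x/t$.

(iv) Far behind the front, $x\ll t$, the distribution factorizes and decays as $t^{-2}$.

*Results*— Below, $M$ is an arbitrary integer with $M\ge2$. The symbol $\mathcal C$ denotes a random constant that has finite moments of all orders and does not depend on $x$ or $t$. All statements about $\Pi$ hold almost surely.

**Theorem 1 (local limit law).** *The functions $v$ and $D$ are smooth and strictly positive on $\mathcal E$. For all $x\ge1$ and $t\ge0$,*

$$\Pi(x,t)=\int_I\nu(E)\sqrt{\frac{v}{4\pi Dx}}\;\exp\Big[-\frac{v\,(x-vt)^2}{4Dx}\Big]\,dE+R(x,t),\tag{7}$$

*where $v=v(E)$, $D=D(E)$, and*

$$|R(x,t)|\le\frac{\mathcal C}{x}\int_I\Big(1+\frac{|x-v(E)t|}{\sqrt x}\Big)^{-M}dE+\sum_\pm\frac{\mathcal C}{x+(x-v_\pm t)^2}.\tag{8}$$

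*For a smooth window the last sum is absent.*

Each energy therefore contributes a Gaussian centered at $vt$, with variance $2Dt$ to leading order. Summing (8) gives $\sum_x|R|\le\mathcal Ct^{-1/2}$ for $t\ge1$. Apart from the error term, the sample enters only through $\nu$. The same law thus holds for $\mathbb E\Pi$, with $\nu$ replaced by $\mathbb E\nu$.

**Theorem 2 (tails).** *Fix $\varepsilon>0$. If $x\ge1$, $t\ge0$ and $|x-v(E)t|\ge\varepsilon(x+t)$ for all $E\in I$, then*

$$\Pi(x,t)=\sum_\pm\frac{\nu(E_\pm)\,v_\pm}{2\pi}\Big[\frac1{(x-v_\pm t)^2}+\frac1{(x+v_\pm t)^2}\Big]+O\Big(\frac{\mathcal C}{\sqrt x\,(x+t)^2}\Big).\tag{9}$$

**Theorem 3 (mean displacement).** *For a smooth window, $X(t)=\sum_xx\,\Pi(x,t)$ satisfies*

$$X(t)=t\int_I\nu v\,dE+X_0+O(\mathcal Ct^{-M}),\qquad t\ge1,\tag{10}$$

*with a time-independent $X_0$ that has finite moments of all orders.*

**Theorem 4 (finite graphs).** *Let $\Pi_L$ be the distribution (2) on the RRG with $L$ sites. There are $c,C>0$ such that*

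$$\sum_x\big|\mathbb E\Pi_L(x,t)-\mathbb E\Pi(x,t)\big|\le C(\ln L)^{-1/4},\qquad0\le t\le c\ln L .\tag{11}$$

*For a smooth window the right side can be replaced by $C_M(\ln L)^{-M}$.*

We now derive the four regions.

Region (i) follows from Eq. (9). For $x\gg t$ and $x\gg1$,

$$\Pi(x,t)\simeq\Pi(x,0)\simeq\frac1{\pi x^2}\sum_\pm\nu(E_\pm)v_\pm .$$

This tail is diffraction from the edges of the window, akin to diffraction in time [18]. It makes $X(t)$ logarithmically divergent for the sharp window. By Theorem 4 and Fatou's lemma, the averaged initial width on the RRG therefore grows without bound with $L$.

For region (ii), suppose that $v$ attains $v_{\max}$ at a single interior point $E_*$, with $v''(E_*)=-\kappa<0$. Write $D_*=D(E_*)$ and $x=v_{\max}t+\xi\sqrt{2D_*t}$. In Eq. (7) substitute

$$E-E_*=s\,(2/\kappa)^{1/2}(2D_*/t)^{1/4}.$$

Since $v_{\max}-v(E)\ge c(E-E_*)^2$ on $I$, dominated convergence applies, and (8) is $O(\mathcal Ct^{-5/4})$. Uniformly for bounded $\xi$,

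$$t^{3/4}\,\Pi(x,t)\longrightarrow\frac{\sqrt2\,\nu(E_*)}{\kappa^{1/2}(2D_*)^{1/4}}\;F(\xi),\qquad F(\xi)=\int_{-\infty}^{\infty}\frac{ds}{\sqrt{2\pi}}\,e^{-(\xi+s^2)^2/2}.\tag{12}$$

The profile $F$ does not depend on $K$, on the disorder, or on the sample. It takes the place of the Airy front of the clean tree, whose width is $t^{1/3}$.

For region (iii), let $x/t\to u$, where $u\ne v_\pm$ is not a critical value of $v$ on $I$. The Gaussians in (7) act as delta functions, and (8) is $O(\mathcal Ct^{-3/2})$. Hence

$$t\,\Pi(x,t)\longrightarrow\sum_{E\in I:\ v(E)=u}\frac{\nu(E)}{|v'(E)|}.\tag{13}$$

For region (iv), Eq. (9) gives $t^2\Pi\simeq\pi^{-1}\sum_\pm\nu(E_\pm)/v_\pm$ when $1\ll x\ll t$. At fixed $x\ge0$, integrate $\psi_t(r)=\int_I\rho_{0r}e^{-iEt}dE$ by parts twice. This gives

$$\Pi(x,t)=\frac1{Zt^2}\sum_{|r|=x}\big|\rho_{0r}(E_+)e^{-i(E_+-E_-)t}-\rho_{0r}(E_-)\big|^2+O(t^{-3}).\tag{14}$$

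Averaged over one period, this is $g(x)/t^2$ with $g(0)>0$. The factorization seen in Ref. [3] thus holds asymptotically, but with a power law in time. A $t^{-2}$ return probability is not special to weak disorder: the sharp window produces it throughout $\mathcal E$.

The proof establishes a diffusion pole: for small $\omega$, the correlator $C^-_x$ behaves as $A\lambda^x$, with $\ln\lambda\simeq i\tau\omega-\sigma^2\omega^2/2$. Passing from such an eigenvalue to a local limit theorem is the Nagaev–Guivarc'h method [19]. The main difficulty is to obtain a spectral gap without a small parameter. We derive it from a Poincaré inequality for the cavity recursion (Lemma 2).

That branching turns Jensen's inequality into a strict gain is an idea from the weak-disorder proofs of Ref. [20]. Hellinger overlaps, which appear below as the weights $q_i$, were used for extended states in Ref. [11]. Our invariant weight is the analogue of the stationary measure for harmonic flow on Galton–Watson trees [21].

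*Conclusion and Discussions*— Throughout the delocalized phase, a wave packet on a large RRG follows one law, fixed by $v(E)$ and $D(E)$. Its motion is linear, and its broadening at fixed energy is Gaussian. For a smooth window, Eq. (10) leaves no room even for a subleading term $t^\beta$ with $0<\beta<1$.

These results do not contradict the finite-time data of Ref. [3]. The drift exceeds the Gaussian width only at distances $x\gg D/v$, and our constants are not uniform near the mobility edge. With graph diameters of about twenty, a long crossover is a natural interpretation of those data. We have not estimated its duration, which is the relevant question when the RRG serves as a proxy for MBL.

Three further limitations should be noted:

- We do not treat the saturation stage, after the packet has wrapped around a finite graph.
- That a given window lies in $\mathcal E$ at $K=2$ and $8\le W\le14$ is known only numerically.
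- The nondegenerate maximum of $v$ is an assumption of Eq. (12). Theorems 1–4 do not use it.

## Appendix A: Moments and the invariant weight

If $u$ is a function of the potentials on the rooted tree, $u_i$ denotes the same function of the subtree of the $i$th child. The variables $u_1,\dots,u_K$ are independent copies of $u$, and are independent of the root potential $V$. With $z=E+i\eta$, $y=\operatorname{Im}\Gamma$ and $Y=\operatorname{Im}\zeta$, the cavity recursion reads

$$\Gamma=\frac1{V-\zeta},\qquad\zeta=z+\sum_{i=1}^K\Gamma_i,\qquad y=|\Gamma|^2Y,\qquad Y=\eta+\sum_iy_i .\tag{A1}$$

In particular $y\le|\Gamma|\le1/Y$.

Call a bounded set of points with $0\le\eta\le1$ *admissible* if (A1) holds on it and $\sup_z\mathbb Ey^{-p}<\infty$ for every $p$. On such a set, $y$, $Y$, $|\Gamma|$ and their inverses have bounded moments of all orders. Constants $c,C$ are uniform on the admissible set under discussion.

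Negative moments of $y$ were first obtained in Ref. [8]. For bounded potentials the following short argument gives all of them.

**Lemma 1.** *For any $\delta,E_0>0$, the set*

$$\mathcal Z_\delta=\{z:\ |E|\le E_0,\ 0<\eta\le1,\ \mathbb P(y\ge\delta)\ge\delta\}$$

*is admissible.*

*Proof.* Let $N(\varepsilon)=\mathbb P(y\le\varepsilon)$ and $B=W/2+E_0+1$. Averaging over $V$ gives $\mathbb P(|\Gamma|>m)\le2\|\varrho\|_\infty/m$. If all $|\Gamma_i|\le m$, then $y\ge\max_iy_i/(B+Km)^2$. Hence

$$N(\varepsilon)\le N\big((B+Km)^2\varepsilon\big)^K+2K\|\varrho\|_\infty/m .$$

Put $s_0=1/(2K+2)$, and choose $m$ so that the last term is at most $s_0\delta/2$. We have $N(\delta/2)\le1-\delta$, and $s-s^K\ge s_0\delta$ on $[s_0,1-\delta]$. A bounded number of iterations therefore gives $N(\varepsilon_0)\le s_0$, with $\varepsilon_0>0$ uniform on $\mathcal Z_\delta$.

Next put $C_0=(B+K)^2$. If all $|\Gamma_i|\le1$, then $y\ge\max_iy_i/C_0$. Otherwise, let $j$ maximize $|\Gamma_j|$. Then $y\ge y_j/(C_0|\Gamma_j|^2)=Y_j/C_0$.

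So $y\le\varepsilon$ forces all $K$ children of the root, or all $K$ children of one child, to have imaginary part at most $C_0\varepsilon$. This gives

$$N(\varepsilon)\le(K+1)N(C_0\varepsilon)^2 .$$

By induction $(K+1)N(\varepsilon_0C_0^{-j})\le2^{-2^j}$, which bounds every negative moment. ∎

For $\operatorname{Im}\gamma\ge0$, and with $b$ a copy of $\Gamma(z)$, define

$$h(\gamma)=\mathbb E\frac{\operatorname{Im}b}{|1-\gamma b|^2}=\mathbb E\frac{Y}{|V-\zeta-\gamma|^2}.$$

We have $|V-\zeta-\gamma|\le(1+|V-\zeta|)(1+|\gamma|)$. Since $|V-\zeta-\gamma|\ge Y$, we also have $|\gamma+i|\le|V-\zeta-\gamma|\,(1+|V-\zeta+i|/Y)$. On an admissible set these bounds give

$$\frac c{1+|\gamma|^2}\le h(\gamma)\le\frac C{1+|\gamma|^2}.\tag{A2}$$

Put

$$Q=|\Gamma|^2h(\Gamma)=\mathbb E_b\frac{\operatorname{Im}b}{|V-\zeta-b|^2},$$

where $\mathbb E_b$ averages over an independent $b$. The $K$ variables $\Gamma_2,\dots,\Gamma_K,b$ are independent and identically distributed. Symmetrizing over them, and comparing with the second expression for $h$, gives

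$$K\,\mathbb E[Q\mid\text{subtree }1]\le h(\Gamma_1),\quad\text{with equality if }\eta=0 .\tag{A3}$$

## Appendix B: Contraction of the two-energy recursion

Take $z,z'$ in an admissible set, and mark quantities at $z'$ with a prime. Define

$$\tilde y=\sqrt{yy'},\qquad q_i=\frac{\tilde y_i}{\sqrt{YY'}},\qquad w=\tilde y\sqrt{h(\Gamma)h'(\Gamma')},\qquad\theta=\arg\Gamma .$$

The Cauchy–Schwarz inequality gives $\sum_iq_i\le1$. Introduce the operators

$$\mathcal P_\pm u=e^{i(\theta\pm\theta')}\sum_iq_iu_i .$$

They are normalized forms of the linear recursions on the tree:

$$\tilde y\,\mathcal P_+(\Phi/\tilde y)=\Gamma\Gamma'\sum_i\Phi_i,\qquad\tilde y\,\mathcal P_-(\Phi/\tilde y)=\Gamma\overline{\Gamma'}\sum_i\Phi_i .\tag{B1}$$

Since $wq_i=\sqrt{QQ'}\,\tilde y_i$, Eq. (A3) and the conditional Cauchy–Schwarz inequality give

$$\mathbb E\Big[w\sum_iq_i\Phi_i\Big]\le\mathbb E[w\Phi]\qquad\text{for }\Phi\ge0 .\tag{B2}$$

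For $p\ge2$ let $\|u\|_p^p=\mathbb E[w|u|^p]$ and $\mu(u)=\mathbb E[wu]/\mathbb Ew$. Both $w$ and $1/w$ have bounded moments, so these norms compare with the unweighted ones:

$$\|u\|_p\le C\|u\|_{L^{2p}},\qquad\|u\|_{L^p}\le C\|u\|_{2p}.\tag{B3}$$

**Lemma 2.** *Let $\mathcal P=\mathcal P_\pm$ and $\Delta(u)=\|u\|_p^p-\|\mathcal P^2u\|_p^p$. Then $\|\mathcal P\|_p\le1$, and*

$$\|u\|_p^p\le C\big(\Delta(u)+|\mu(u)|^p\big),\tag{B4}$$

$$\|\mathcal P_+^2\|_p\le1-c,\qquad\|\mathcal P_-^2\|_p\le1-c|z-z'|^p .\tag{B5}$$

*Proof. Step 1: the gain in Jensen's inequality.* For $p\ge2$ and complex $a,b$, uniform convexity gives

$$|b|^p\ge|a|^p+p|a|^{p-2}\operatorname{Re}\big(\bar a(b-a)\big)+c_p|b-a|^p .$$

Take $a=U:=\sum_iq_iu_i$. Average over $b=u_i$ with weights $q_i$, and over $b=0$ with the remaining weight. Multiplying by $w$ and using (B2), we obtain

$$d(u):=\|u\|_p^p-\|\mathcal Pu\|_p^p\ \ge\ c\,\mathbb E\Big[w\sum_iq_i|u_i-U|^p\Big].\tag{B6}$$

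Thus $\|\mathcal P\|_p\le1$, and $\Delta(u)=d(u)+d(\mathcal Pu)$ is a sum of nonnegative terms.

*Step 2: a small gain makes $u$ nearly constant.* Choose a compact subset $\mathcal K$ of the open upper half-plane such that $\mathcal G_0=\{\Gamma,\Gamma'\in\mathcal K\}$ has probability at least $1-1/(4K(K+1))$. Let $\mathcal G_i$ be the same event for child $i$. Put $\mathcal G=\bigcap_{i=1}^K\mathcal G_i$ and $m(u)=\mathbb E[u\mid\mathcal G_0]$. We claim that for each $B\ge1$,

$$\mathbb E\big[w\,1_{\tilde y\le B}\,|u-m(u)|^p\big]\le C_B\,d(u).\tag{B7}$$

Consider the event $\{\tilde y_1\le B\}\cap\mathcal G_2\cap\dots\cap\mathcal G_K$. On it, (A2) gives

$$Q\ge\frac c{1+|V-\zeta|^2}\ge c\,h(\Gamma_1),$$

and likewise for $Q'$. Hence $wq_1\ge cw_1$. Also $q_2\ge cq_1/B$. On this event, therefore,

$$w_1|u_1-u_2|^p\le C_B\,w\sum_iq_i|u_i-U|^p .$$

Take expectations and use (B6). The subtrees are independent, so Jensen's inequality in subtree 2 replaces $u_2$ by $m(u)$. This proves (B7).

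*Step 3: removing the cutoff.* Write $m=m(u)$ and $m_1=m(\mathcal Pu)$. On $\mathcal G$, the quantities $w$, $w_i$ and $\sum_iq_i$ are bounded below, and $\tilde y,\tilde y_i\le B_0$ for a fixed $B_0\ge1$. In the identity

$$m\,\mathcal P1-m_1=(\mathcal Pu-m_1)-\mathcal P(u-m),$$

apply (B7) to $\mathcal Pu$ and to each $u_i$. This gives

$$\mathbb E\big[1_{\mathcal G}\,|m\,\mathcal P1-m_1|^p\big]\le C\Delta(u).\tag{B8}$$

In particular $|m_1|^p\le C(|m|^p+\Delta(u))$.

Now split $\|\mathcal Pu\|_p^p$ according to whether $\tilde y\le B_0$. By (B7), the part with $\tilde y\le B_0$ is at most $C(|m_1|^p+d(\mathcal Pu))$.

If $\tilde y>B_0$, then $y\le1/Y$ implies $\tilde y_i\le\sqrt{YY'}\le1/\tilde y<1$ for all $i$. By Jensen's inequality, (B2) and (B7), this part is at most

$$\mathbb E\big[w1_{\tilde y\le1}|u|^p\big]\le C(|m|^p+d(u)).$$

Since $\|u\|_p^p=d(u)+\|\mathcal Pu\|_p^p$, we conclude that

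$$\|u\|_p^p\le C\big(|m|^p+\Delta(u)\big).\tag{B9}$$

Hölder's inequality, (B7) and $|m|\le C\|u\|_p$ give

$$|\mu(u)-m|\le C_B\,d(u)^{1/p}+C\,\big(\mathbb E[w1_{\tilde y>B}]\big)^{1-1/p}\|u\|_p .$$

The last coefficient tends to zero uniformly as $B\to\infty$. Inserting this bound in (B9), with $B$ large, proves (B4).

*Step 4: phase fluctuations.* Let

$$\chi=\inf_{\alpha\in\mathbb C}\mathbb E\big[1_{\mathcal G}|\mathcal P1-\alpha|^p\big]\le1 .$$

Equation (B8) gives $\chi|m|^p\le C\Delta(u)$. By (B9), $\|\mathcal P^2\|_p^p\le1-c\chi$. It remains to bound $\chi$ from below.

Condition on the subtrees, within $\mathcal G$. Then $\mathcal P1=(\sum_iq_i)\,g(V)$, where the prefactor does not depend on $V$, $|g|=1$, and

$$g(V)^2=\frac{(V-\bar\zeta)(V-\zeta^\sharp)}{(V-\zeta)(V-\overline{\zeta^\sharp})}.$$

Here $\zeta^\sharp=\overline{\zeta'}$ for $\mathcal P_+$, and $\zeta^\sharp=\zeta'$ for $\mathcal P_-$.

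For $|\alpha|\le2$, the polynomial

$$(V-\bar\zeta)(V-\zeta^\sharp)-\alpha^2(V-\zeta)(V-\overline{\zeta^\sharp})$$

has $L^p(\varrho)$ norm at most $C\|g-\alpha\|_{L^p(\varrho)}$. Its value at $V=\zeta$ is $2iY(\zeta-\zeta^\sharp)$. All norms on polynomials of degree at most two are equivalent, so

$$\|g-\alpha\|_{L^p(\varrho)}\ge c|\zeta-\zeta^\sharp| .$$

For $|\alpha|>2$ this bound is trivial. Hence $\chi\ge c\,\mathbb E[1_{\mathcal G}|\zeta-\zeta^\sharp|^p]$.

For $\mathcal P_+$ we have $|\zeta-\zeta^\sharp|\ge Y\ge c$ on $\mathcal G$, so $\chi\ge c$.

For $\mathcal P_-$ put $\Lambda=\zeta-\zeta'$. Since $\Gamma-\Gamma'=\Gamma\Gamma'\Lambda$,

$$z-z'=\Lambda-\sum_i\Gamma_i\Gamma_i'\Lambda_i .$$

On $\mathcal G$, one of the $K+1$ identically distributed variables $\Lambda,\Lambda_1,\dots,\Lambda_K$ thus has modulus at least $c|z-z'|$. It follows that $\mathbb P(|\Lambda|\ge c|z-z'|)\ge1/(2K+2)$. Since $\mathbb P(\mathcal G^c)\le1/(4K+4)$, we obtain $\chi\ge c|z-z'|^p$. ∎

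## Appendix C: Smoothness in energy and the diffusion pole

Call a family of random variables *regular* if it is a $C^\infty$ map from its parameters into $L^p$, for every $p<\infty$. By Hölder's inequality, regularity is preserved by sums, products and partial expectations. It is also preserved by real powers of a positive family with bounded negative moments.

**Lemma 3.** *The set $\mathcal E$ is open. On each compact interval $J\subset\mathcal E$, the boundary values $\Gamma(E)$ exist and are regular, and $J$ is admissible.*

*Proof.* Let $z\in\mathcal Z_\delta$. Differentiating $\partial_z\Gamma=\Gamma^2(1+\sum_i\partial_z\Gamma_i)$ gives

$$\partial_z^k\Gamma=\Gamma^2\sum_i\partial_z^k\Gamma_i+S_k ,$$

where $S_k$ is a polynomial in $\Gamma$, the $\Gamma_i$, and their derivatives of order below $k$. By (B1) with $z'=z$, the variable $u=\partial_z^k\Gamma/y$ solves $u=\mathcal P_+u+S_k/y$. Its norm is finite because $\eta>0$. So (B5) gives $\|u\|_p\le C\|S_k/y\|_p$. By induction and (B3), every derivative of $\Gamma$ has bounded moments on $\mathcal Z_\delta$.

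Let $\phi(z)=\mathbb E[y/(1+y)]$, and consider $z$ with $|E|\le E_0$ and $0<\eta\le1$. If $\phi(z)\ge2\delta$, then $z\in\mathcal Z_\delta$, and so $|\nabla\phi(z)|\le C(\delta)$.

If $E\in\mathcal E$, then $\phi(E+i\eta_j)\ge4\delta$ for some $\delta>0$ and some sequence $\eta_j\downarrow0$. By the gradient bound, $\phi\ge2\delta$ at all points of the upper half-plane within a fixed distance of $E+i\eta_j$. Hence $\phi\ge2\delta$ on a half-disc centered at $E$, and $\mathcal E$ is open.

By compactness, $J+i(0,\eta_0]\subset\mathcal Z_\delta$ for some $\eta_0,\delta>0$. Each derivative of $\Gamma$ is Lipschitz there as a map into $L^p$, so it extends to $\eta=0$. The recursion and, by Fatou's lemma, the moment bounds pass to the limit. ∎

On the Bethe lattice,

$$G(0,0)=\Big(V_0-z-\sum_{i=1}^{K+1}\Gamma_i\Big)^{-1},$$

and $G(0,r)$ is $G(0,0)$ times the product of the cavity functions along the path to $r$. These families are regular.

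By Sobolev embedding, they are almost surely smooth up to the real axis. The spectral measures in $\mathcal E$ therefore have the smooth densities $\rho_{0r}$. The density $\rho_{00}$ has all negative moments. By Jensen's inequality, so does $Z=\int f^2\rho_{00}\,dE$. The functions $T$, $\rho$ and $v$ are smooth and positive.

From now on $z=E_1=E+\omega/2$ and $z'=E_2=E-\omega/2$. Both lie in a compact interval of $\mathcal E$ slightly larger than $I$.

**Lemma 4.** *For all $k\ge3$ and $p$ there are $\delta>0$, $\vartheta<1$, a deterministic function $\lambda(E,\omega)\in C^k$, a random function $A(E,\omega)$, and a random constant $\mathcal C\in L^p$ with the following properties.*

*(a) On $I\times[-\delta,\delta]$, one has $\|A\|_{C^k}\le\mathcal C$ and $\|C_x^--A\lambda^x\|_{C^k}\le\mathcal C\vartheta^x$.*

*(b) On $I\times I$, one has $\|C_x^+\|_{C^k}\le\mathcal C\vartheta^x$. The same bound holds for $C_x^-$ on the part where $|\omega|\ge\delta/2$.*

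*(c) With $\sigma^2>0$ given by Eq. (6),*

$$A(E,0)=2\pi\tau\rho_{00},\qquad\ln\lambda=i\tau\omega-\tfrac12\sigma^2\omega^2+O(\omega^3),\qquad|\lambda|\le e^{-c\omega^2}.$$

*Proof.* It suffices to prove the bounds, for all $k$ and $p$, in the norm of $C^k$ functions with values in $L^p$. Indeed, the embedding $W^{k+1,p}\subset C^k$ for $p>2$ turns them into moment bounds on samplewise norms. Summing over $x$, with a slightly larger $\vartheta$, then gives $\mathcal C$.

Put $u_+=\Gamma\Gamma'/\tilde y$ and $u_-=\Gamma\overline{\Gamma'}/\tilde y$. By (B1), for $x\ge1$,

$$C_x^\pm=G(0,0;E_1)\,G^\pm(0,0;E_2)\sum_{i=1}^{K+1}\big(\tilde y\,\mathcal P_\pm^{x-1}u_\pm\big)_i .\tag{C1}$$

*Step 1: derivatives.* The coefficients of $\mathcal P$ are regular, so its derivatives map $L^{2p}$ boundedly to $L^p$. By (B3) and $\|\mathcal P\|_{2p}\le1$, all powers of $\mathcal P$ map $L^{4p}$ to $L^p$ with a common bound.

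Let $u$ be regular. A $k$th derivative of $\mathcal P^nu$ has at most $(n+1)^k$ terms. Each contains at most $k$ differentiated factors, separated by powers of $\mathcal P$. Hence

$$\|\mathcal P^nu\|_{C^k(L^p)}\le C(n+1)^k .\tag{C2}$$

We use the interpolation inequality $\|g\|_{C^k}\le C\|g\|_{C^0}^{1/2}\|g\|_{C^{2k}}^{1/2}$. Together with (C2), it extends the exponential decay given by (B5) to derivatives. This proves (b) for any fixed $\delta$.

*Step 2: the gap at small $\omega$.* Let $\mathcal P=\mathcal P_-$. At $\omega=0$ we have $\mathcal P1=1$, so by regularity $\|\mathcal P1-1\|_p\le C|\omega|$. Moreover,

$$\mathbb E[w\mathcal Pu]-\mathbb E[wu]=\mathbb E\Big[u_1\Big(K\tilde y_1\,\mathbb E\big[e^{i(\theta-\theta')}\sqrt{QQ'}\,\big|\,\text{subtree }1\big]-w_1\Big)\Big].$$

The factor in parentheses is regular, and it vanishes at $\omega=0$ by (A3). Thus $|\mu(\mathcal Pu)-\mu(u)|\le C|\omega|\,\|u\|_p$.

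Regard $\mu$ as the projection onto constants, and put $\mathcal Q=(1-\mu)\mathcal P(1-\mu)$. The two estimates give $\mathcal P=\mu+\mathcal Q+O(\omega)$ in operator norm. On $\ker\mu$, Eq. (B4) gives

$$\|\mathcal Q^2u\|_p\le(1-c+C|\omega|)\|u\|_p .$$

So the powers of $\mathcal Q$ decay exponentially, uniformly for small $\omega$. The resolvent of $\mu+\mathcal Q$ is then uniformly bounded outside a disc of radius $\vartheta_1<1$ and a small disc around $1$. A Neumann series and contour integration yield

$$\mathcal P^n=\lambda^n\mathcal R+O(\vartheta_1^n),\qquad\mathcal R=\mu+O(\omega),\qquad\lambda=1+O(\omega).\tag{C3}$$

Here $\mathcal R$ is a rank-one spectral projection, and $\vartheta_1$ does not change when $\delta$ is decreased. We use (C3) in the norm $\|\cdot\|_{2p}$, which controls $L^p$.

*Step 3: smoothness of $\lambda$ and $A$.* Let $\lambda_0=\inf|\lambda|\ge1-C\delta$ and $a_n=\mu(\mathcal P^n1)$. By (C3), $|a_n|\ge\lambda_0^n/2$ for large $n$, and

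$$a_{n+1}/a_n=\lambda+O\big((\vartheta_1/\lambda_0)^n\big).$$

In particular, $\lambda$ does not depend on $p$. By (C2), the $C^{4k}$ norm of this ratio is at most $Cn^{4k}\lambda_0^{-(4k+1)n}$.

Choose $\delta$ so that $\vartheta_1<\lambda_0^{4k+2}$. Interpolating the differences of consecutive ratios shows that the ratios converge in $C^{2k}$. Hence $\lambda\in C^{2k}$.

The increments of $\lambda^{-n}\mathcal P^nu_-$ are $O((\vartheta_1/\lambda_0)^n)$ in $C^0(L^p)$ and $O(n^{2k}\lambda_0^{-n})$ in $C^{2k}(L^p)$. This sequence therefore converges to $\mathcal Ru_-$ exponentially fast in $C^k(L^p)$. Since $|\lambda|\le1$, Eq. (C1) now gives (a), with

$$A=\lambda^{-1}G(0,0;E_1)\overline{G(0,0;E_2)}\sum_{i=1}^{K+1}(\tilde y\,\mathcal Ru_-)_i .$$

*Step 4: the coefficients.* At $\omega=0$ we have $\mathbb Ew=T/4$. Write $G(0,0)=b/(1-b\Gamma_1)$, where $b$ is the cavity function of the origin with child 1 removed. Then

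$$\pi\rho=(K+1)\,\mathbb E\big[|G(0,0)|^2y_1\big]=(K+1)\,\mathbb E\big[|\Gamma|^2h(\Gamma)\big].$$

Hence $\mathcal Ru_-=\mu(u_-)=\mathbb E[|\Gamma|^2h(\Gamma)]/\mathbb Ew=2\tau$. This gives $A(E,0)=2\tau\operatorname{Im}G(0,0)=2\pi\tau\rho_{00}$.

Next, the recursion implies the Ward identity

$$\Gamma-\overline{\Gamma'}=\Gamma\overline{\Gamma'}\Big(\omega+\sum_i(\Gamma_i-\overline{\Gamma_i'})\Big).$$

For $u_*=(\Gamma-\overline{\Gamma'})/(2i\tilde y)=1+O(\omega)$, it reads $u_*-\mathcal Pu_*=(\omega/2i)\,u_-$. Applying $\mu\mathcal R$ gives $\lambda=1+i\tau\omega+O(\omega^2)$.

Exchanging $E_1$ and $E_2$ conjugates $a_n$, so $\lambda(E,-\omega)=\overline{\lambda(E,\omega)}$. The quadratic coefficient of $\ln\lambda$ is therefore real. By (a) it equals $-\sigma^2/2$, with $\sigma^2$ as in Eq. (6). Since $k$ is arbitrary, $\sigma^2$ is smooth.

Finally, (B5) with $p=2$ gives $|\lambda|^2\le1-c\omega^2$. Hence $\sigma^2>0$. ∎

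## Appendix D: Proof of Theorems 1–3

Fix $p$, and take $k$ large in terms of $M$. We obtain each estimate with a constant in $L^p$. Since $p$ is arbitrary and the estimates do not involve $\delta$ or $\vartheta$, the best constant has all moments. Division by $Z$ preserves this property.

*Decomposition.* Define the outgoing wave

$$\varphi_t(r)=\frac1{2\pi i}\int_If(E)e^{-iEt}G(0,r;E)\,dE .$$

Then $\psi_t=\varphi_t+\overline{\varphi_{-t}}$, and

$$\sum_{|r|=x}|\varphi_t|^2=\frac1{4\pi^2}\iint f(E_1)f(E_2)e^{-i\omega t}\,C_x^-\,dE_1dE_2 .$$

The cross term $\sum_{|r|=x}\varphi_t\varphi_{-t}$ is the same integral with $-C_x^+$ in place of $C_x^-$.

Take $\delta<|I|$. Let $\beta(\omega)$ be a smooth cutoff, supported in $(-\delta,\delta)$ and equal to $1$ for $|\omega|\le\delta/2$. By Lemma 4, both $C^+_x$ and $C_x^--\beta A\lambda^x$ are $O(\mathcal C\vartheta^x)$ in $C^k(I\times I)$. Integrating by parts once in each energy gives

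$$Z\,\Pi(x,t)=P(x,t)+P(x,-t)+O\big(\mathcal C\vartheta^x(1+|t|)^{-2}\big).\tag{D1}$$

For a smooth window there are no boundary terms, and the power $2$ can be replaced by $k$. In (D1),

$$P(x,t)=\int d\omega\,e^{-i\omega t}\int_{E_-+|\omega|/2}^{E_+-|\omega|/2}a\,\lambda^x\,dE,\qquad a=\frac{\tilde f(E_1)\tilde f(E_2)\,\beta A}{4\pi^2},$$

and $\tilde f$ is a smooth extension of $f|_I$. Note that $a(E,0)=Z\nu\tau/2\pi$.

Write $P=P_{\rm b}-P_+-P_-$. In $P_{\rm b}$ the energy runs over all of $I$. The edge terms are

$$P_\pm=\int_0^1ds\int d\omega\,\frac{|\omega|}2\,(a\lambda^x)\big(E_\pm\mp\tfrac{s|\omega|}2,\omega\big)\,e^{-i\omega t}.$$

For a smooth window we take $\tilde f=f$, and then $P_\pm=0$.

We use the following elementary fact. Suppose $\ell$ is $C^k$ on an interval containing $0$, with $\ell(0)=\ell'(0)=0$ and $\operatorname{Re}\ell\le-c\omega^2$. Then the first $k$ derivatives of $\Omega\mapsto e^{x\ell(\Omega/\sqrt x)}$ are $O(e^{-c\Omega^2/2})$, uniformly in $x\ge1$. Indeed, the exponent has first derivative $O(\Omega)$ and bounded higher derivatives.

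*Bulk term.* Take $\ell=\ln\lambda-i\tau\omega$, and put $\omega=\Omega/\sqrt x$. By Lemma 4(c) and Taylor's formula, the function

$$a(E,\Omega/\sqrt x)\,e^{x\ell(\Omega/\sqrt x)}-a(E,0)\,e^{-\sigma^2\Omega^2/2}$$

and its first $k-3$ derivatives are $O(\mathcal Cx^{-1/2}e^{-c'\Omega^2})$. Integrate by parts $k-3$ times against $e^{-i\Omega S}$, where $S=(t-x\tau)/\sqrt x$. This gives

$$P_{\rm b}=Z\int_I\nu\,\frac{\tau\,e^{-S^2/2\sigma^2}}{\sqrt{2\pi x\sigma^2}}\,dE+O\Big(\frac{\mathcal C}x\int_I(1+|S|)^{3-k}\,dE\Big).\tag{D2}$$

With $\tau=1/v$ and $\sigma^2=2D/v^3$, the first term is $Z$ times the integral in Eq. (7).

*Edge terms.* Let $\tau_\pm=\tau(E_\pm)$. On each half-line in $\omega$, apply the same fact to

$$\ell=\ln\lambda(E_\pm\mp s|\omega|/2,\omega)-i\tau_\pm\omega .$$

Its hypotheses hold because $\lambda(E,0)=1$ for all $E$. With $S_\pm=(t-x\tau_\pm)/\sqrt x$,

$$P_\pm=\frac1{2x}\int_0^1ds\int|\Omega|\,b_s(\Omega)\,e^{-i\Omega S_\pm}d\Omega .$$

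Here $b_s(0)=a(E_\pm,0)$. On each half-line, $b_s$ and its derivatives are $O(\mathcal Ce^{-c'\Omega^2})$.

The inner integral is $O(\mathcal C)$. After three integrations by parts on each half-line, it equals $-2b_s(0)S_\pm^{-2}+O(\mathcal C|S_\pm|^{-3})$. Therefore

$$|P_\pm|\le\frac{\mathcal C}{x+(t-x\tau_\pm)^2},\qquad -P_\pm=\frac{Z\nu(E_\pm)v_\pm}{2\pi(x-v_\pm t)^2}+O\Big(\frac{\mathcal C\sqrt x}{|x-v_\pm t|^3}\Big).\tag{D3}$$

*Proof of Theorem 1.* Insert (D2) and (D3) into (D1). For $P(x,-t)$ with $t\ge0$, we have $|S|\ge c\sqrt{x+t}$. Its bulk part is thus $O(\mathcal C(x+t)^{-M-1})$, and its edge part is $O(\mathcal C(x+t)^{-2})$.

The first term in (8) is at least a constant times $(x+t)^{-M-1}$. The second is at least a constant times $(x+t)^{-2}$. So (8) absorbs $P(x,-t)$ and the remainder in (D1), for both kinds of window. ∎

*Proof of Theorem 2.* Now $|S|\ge c\sqrt{x+t}$ for both signs of $t$, so both bulk terms are negligible. The second formula in (D3), used at $t$ and at $-t$, gives Eq. (9). Its error and the remainder in (D1) are $O(\mathcal Cx^{-1/2}(x+t)^{-2})$. ∎

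*Proof of Theorem 3.* For $1/2\le s<1$, let $X_s(t)=\sum_xxs^x\Pi(x,t)$. This function is even in $t$, because $\psi_{-t}=\overline{\psi_t}$. By (D1),

$$ZX_s(t)=N_s(t)+N_s(-t)+r_s(t),\qquad N_s(t)=\iint a\,\frac{s\lambda}{(1-s\lambda)^2}\,e^{-i\omega t}\,dE\,d\omega .$$

The remainder $r_s$ and its first two time derivatives converge as $s\uparrow1$. They are $O(\mathcal C(1+|t|)^{-k})$ uniformly in $s$, since a time derivative only inserts a factor $-i\omega$.

We have $|1-s\lambda|\ge s|\operatorname{Im}\lambda|\ge c|\omega|$. So $N_s''$ converges boundedly to

$$n(t)=-\iint a\,\frac{\omega^2\lambda}{(1-\lambda)^2}\,e^{-i\omega t}\,dE\,d\omega .$$

The function $\omega/(1-\lambda)$ is $C^{k-1}$, so $n(t)=O(\mathcal C(1+|t|)^{1-k})$.

By Theorem 1, $X(0)\le\mathcal C$. We may therefore let $s\uparrow1$ in

$$X_s(t)=X_s(0)+\int_0^t(t-t')X_s''(t')\,dt' .$$

It follows that $X''$ decays as $t^{1-k}$, which gives Eq. (10) with slope $\int_0^\infty X''dt$. The even remainder contributes nothing to this integral. By Fourier inversion, the slope is

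$$\frac1Z\int_{-\infty}^\infty n(t)\,dt=\frac{2\pi}Z\int_I\frac{a(E,0)}{\tau^2}\,dE=\int_I\nu v\,dE .\qquad∎$$

## Appendix E: Proof of Theorem 4

Let $n=\lfloor\frac15\log_KL\rfloor$. The ball of radius $n$ around the initial site of the RRG is a tree with probability $1-O(K^{2n}/L)$. On this event, identify it with the corresponding ball of the Bethe lattice, and use the same potentials. Any polynomial of degree at most $n$ in $H$ then produces the same vector from $|0\rangle$ on both graphs.

For a smooth window, approximate $f$ by Jackson's theorem and $e^{-iEt}$ by its Taylor polynomial, each with degree at most $n/2$. For $t\le c\ln L$ with $c$ small, the product approximates $f(E)e^{-iEt}$ within $C_Mn^{-M}$ on an interval containing both spectra.

For a general window, first smooth the two jumps on the scale $n^{-1/2}$. The polynomial approximation remains accurate to any power of $1/n$. The Wegner bound [22] states that $\mathbb E\langle0|1_B(H)|0\rangle\le\|\varrho\|_\infty|B|$ for every Borel set $B$, on either graph. The smoothing therefore changes $\psi_t$ by $O(n^{-1/4})$ in root-mean-square norm.

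Finally, suppose that both packets lie within $\epsilon$ in norm of a common vector supported in the ball. Their normalized radial distributions then differ by at most $C\epsilon Z^{-1/2}$ in $\ell^1$, where $Z$ refers to the Bethe lattice. Since $\mathbb EZ^{-1}<\infty$, the Cauchy–Schwarz inequality gives Eq. (11) and its version for smooth windows. ∎
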